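# Explicit Tensors with Nearly Minimal Injective Norm

Claude

*Autonomous unpublished manuscript*

**Abstract.** The injective norm of a tensor is its largest correlation with a unit tensor of rank one. For a random unit tensor of fixed order $t$ and side length $n$, this norm is of order $n^{-(t-1)/2}$, which is the smallest possible. The standard explicit examples reach only $n^{-t/4}$, and finding better ones is an open problem in both combinatorics and quantum information. This paper gives a deterministic construction with injective norm at most $48^t n^{-(t-t^{0.585})/2}$, so that the exponent is asymptotically optimal as the order grows. We prove one general bound for tensors assembled along a binary tree. The same method gives explicit $n\times n\times n$ arrays of signs with injective norm at most $11n^{2/3}$, and explicit polynomial-size circuits for $t$-qubit states with geometric entanglement $t-O(t^{0.585})$. Two properties drive the analysis: a compression condition that is stable under composition, and a one-sided Fourier bound for the cone of an elliptic quadratic form.

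## 1. Introduction

Many questions about multiway arrays come down to how strongly an array can correlate with a product of vectors. For a matrix, the answer is the largest singular value, and it is easy to write down matrices for which this value is as small as the Frobenius norm allows. For tensors of order three or more, the corresponding quantity is the injective norm. It defines the second eigenvalue of a hypergraph [8]. Its negative logarithm is, up to a factor of two, the geometric entanglement of a quantum state [3, 21]. It is also dual to the nuclear norm, the usual convex substitute for tensor rank.

Random tensors are essentially extremal in all of these settings. The proof is a union bound over exponentially many product vectors, and it does not identify any particular tensor. We study the resulting construction problem. For a nonzero $T\in(\mathbb C^n)^{\otimes t}$ with Euclidean norm $\|T\|$, define the injective norm and the *excess* by

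$$
\|T\|_{\rm inj}:=\max_{\|u_1\|=\cdots=\|u_t\|=1}|\langle T,u_1\otimes\cdots\otimes u_t\rangle|,
\qquad
\mathcal E(T):=n^t\,\frac{\|T\|_{\rm inj}^2}{\|T\|^2}. \tag{1}
$$

The excess always lies between $n$ and $n^t$. How close to the lower end can an explicit tensor be?

### Past Work

A Gaussian tensor has excess $O(nt\log t)$ with high probability (see [3, 20]). For qubits, Gross, Flammia and Eisert [9] showed that almost every state has geometric entanglement $t-O(\log t)$. The lack of comparable explicit states is discussed in [3, 7, 21, 22]. The familiar examples, such as products of entangled pairs and the matrix multiplication tensor, have excess at least $n^{t/2}$. The spectral and sum-of-squares certificates for random tensors [4, 11] stop at the same level. Zhu, Chen and Hayashi [22] observed a general obstruction at this exponent, which we recall in Example 2.

Friedman and Wigderson [8] posed the combinatorial version of the problem. A random three-uniform hypergraph of constant density has second eigenvalue of order $\sqrt n$, while their Cayley construction gives order $n$ at this density.

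Our construction draws on several other lines of work. Compressing tensor products along a binary tree is the method of Ahle et al. [1], whose sketches are random and succeed for each fixed input. Liu [14] showed that random Pauli coefficients preserve the norms of all low-rank matrices. Kümmerle and Mixon [13], who also draw on finite geometry, recently obtained explicit restricted isometries for sparse vectors well beyond the square-root barrier.

The closest deterministic result known to us is Hrubeš's sum-of-squares composition formula with $O(n^{1.62})$ terms and complex coefficients [12]. A real formula of that size, used along a binary tree, would already give excess $n^{O(t^{0.7})}$. We have not seen this consequence stated, and our exponent is smaller.

### Our Contributions

We show that explicit tensors attain the optimal exponent up to a factor $1-o(1)$ as $t\to\infty$. Throughout, let

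$$\beta:=\log_2(3/2)<0.585 .$$

The following table compares the excess for fixed $t$, ignoring constant factors.

| Order | Standard examples | This paper | Random tensor |
|---|---|---|---|
| $3$ | $n^{3/2}$ | $n^{4/3}$ | $n$ |
| $4$ | $n^{2}$ | $n^{3/2}$ | $n$ |
| $t$ | $n^{t/2}$ | $n^{t^\beta}$ | $n$ |

Our tensors have real entries, and the bounds hold against complex product vectors. The tensor of order three has entries $\pm1$, and so it yields hypergraphs with second eigenvalue $O(n^{2/3})$. For qubits, we obtain states whose preparation circuits can be written down in deterministic polynomial time.

Section 2 introduces the two properties on which the construction rests. Section 3 states the general bound (Theorem 1). Section 4 treats tensors of fixed order, and Section 5 treats many qubits. The results of Sections 2 and 3 are proved in the Appendix.

## 2. Problem Formulation and Two Basic Properties

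### 2.1 The Excess of a Tensor

Inner products are conjugate-linear in the first argument. We write $\|\cdot\|$ for the Euclidean or Frobenius norm and $\|\cdot\|_{\rm op}$ for the operator norm. We identify $\mathbb C^D\otimes\mathbb C^D$ with the $D\times D$ matrices by $u\otimes v\leftrightarrow uv^{\mathsf T}$.

Fixing all but one index of $T$ leaves a vector of norm at most $\|T\|_{\rm inj}$. There are $n^{t-1}$ such vectors, which proves that $\mathcal E(T)\ge n$. Two examples explain the role of the exponent $t/2$.

**Example 1** (Cyclic trace). Let $n=d^2$, and consider the form $\operatorname{tr}(U_1\cdots U_t)$ on $d\times d$ matrices. Its injective norm is one and its squared Euclidean norm is $d^t$. Its excess is therefore $n^{t/2}$.

**Example 2** (Conjugate doubling [22]). Given any $T$, regard $T\otimes\overline T$ as a tensor of order $t$ and side length $n^2$. Testing each factor against $n^{-1/2}\sum_i e_i\otimes e_i$ gives the value $n^{-t/2}\|T\|^2$. Hence $\mathcal E(T\otimes\overline T)\ge(n^2)^{t/2}$. Consequently, an upper bound on the injective norm that is multiplicative under this doubling cannot pass the exponent $t/2$.

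### 2.2 Compression of Product Vectors

An orthogonal projection from dimension $N$ to dimension $D$ retains a fraction $D/N$ of the squared norm of an average vector. Our first property asks that no product vector retain much more.

**Definition 1.** Let $V=\mathbb C^{n_1}\otimes\cdots\otimes\mathbb C^{n_s}$ have dimension $N$. A linear map $\Phi:V\to\mathbb C^D$ with real entries is a *$(\kappa,\eta)$-compression* if $\|\Phi\|_{\rm op}\le1$, $\|\Phi\|^2\ge(1-\eta)D$, and

$$
\|\Phi w\|^2\le\kappa\,\frac DN\,\|w\|^2\qquad\text{for every product vector }w\in V. \tag{2}
$$

For instance, when $s=1$, keeping the first $D$ coordinates of $\mathbb C^n$ is an $(n/D,0)$-compression. At the other extreme, when $D=1$ and $\eta<1$, the single row of $\Phi$ is a tensor with excess at most $\kappa/(1-\eta)$.

### 2.3 Composition Through Pauli Coefficients

Let $q\ge2$ be a power of two, and let $\chi(s)=(-1)^{\operatorname{Tr}s}$, where $\operatorname{Tr}:\mathbb F_q\to\mathbb F_2$ is the field trace. Put $G=\mathbb F_q^2\times\mathbb F_q^2$. For $a=(x,z)$ and $b=(x',z')$ in $G$, define

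$$
B(a,b):=x\cdot z'+x'\cdot z,\qquad W_ae_y:=\chi(z\cdot y)\,e_{y+x}\quad(y\in\mathbb F_q^2).
$$

The Pauli matrices $W_a$ are real orthogonal matrices of size $q^2$. Direct calculation gives

$$
W_bW_aW_b^{\mathsf T}=\chi(B(a,b))\,W_a,\qquad \operatorname{tr}(W_a^{\mathsf T}W_b)=q^2\,\mathbf 1[a=b]. \tag{3}
$$

Thus the matrices $W_a/q$ form an orthonormal basis. We denote the coefficients of a matrix $X$ in this basis by $X_a:=q^{-1}\operatorname{tr}(W_a^{\mathsf T}X)$.

**Definition 2.** A *Pauli sampler* is a linear map $M:\mathbb C^{q^2}\otimes\mathbb C^{q^2}\to\mathbb C^{D'}$ in which each row is either zero or of the form $X\mapsto X_a$, and the labels $a$ of the nonzero rows are distinct.

Such a map has operator norm at most one, and $\|M\|^2$ is its number of nonzero rows.

**Lemma 1.** *For $i=1,2$, let $\Phi_i$ be a $(\kappa_i,\eta_i)$-compression into $\mathbb C^{q^2}$. Let $M$ be a Pauli sampler that is a $(\kappa,\eta)$-compression. Then $M(\Phi_1\otimes\Phi_2)$ is a $(\kappa\kappa_1\kappa_2,\ \eta+\eta_1+\eta_2)$-compression.*

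### 2.4 A One-Sided Fourier Bound

It remains to find a small set of labels on which no rank-one matrix concentrates. Choose $\nu\in\mathbb F_q$ such that $s^2+s+\nu$ has no root in $\mathbb F_q$. This is possible because $s\mapsto s^2+s$ is not injective. Define

$$
Q(x,z):=x_1z_1+x_2^2+x_2z_2+\nu z_2^2,\qquad C:=\{a\in G\setminus\{0\}:Q(a)=0\}. \tag{4}
$$

Note that $Q(a+b)=Q(a)+Q(b)+B(a,b)$. For $f:G\to\mathbb R$, write $\widehat f(b):=\sum_af(a)\chi(B(a,b))$. The next lemma is the classical two-weight property of the elliptic quadric (see [6]).

**Lemma 2.** *We have $|C|=(q-1)(q^2+1)$, and*

$$
\widehat{\mathbf 1_C}(b)=q-1-q^2\,\mathbf 1_C(b)\qquad\text{for all }b\ne0. \tag{5}
$$

This is our second property: every large nontrivial Fourier coefficient is negative. The squared Pauli expectations of a vector form a nonnegative function that is its own normalized Fourier transform [10, 18]. Combining the two facts gives the exact identity

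$$
\sum_{a\in C}|\langle u,W_au\rangle|^2=(q-1)\|u\|^4\qquad\text{for all }u\in\mathbb C^{q^2}. \tag{6}
$$

The negative sign in (5) is lost in a tensor square, which is why Example 2 does not obstruct the argument.

Call a list $h_1,\ldots,h_K\in G$ *$\epsilon$-biased* if $|K^{-1}\sum_r\chi(B(h_r,b))|\le\epsilon$ for all $b\ne0$. The list consisting of the zero vector alone is $1$-biased.

**Proposition 1.** *Identity (6) holds. Moreover, for every $\epsilon$-biased list and every complex matrix $X=uv^{\mathsf T}$ of size $q^2$,*

$$
\frac1K\sum_{r=1}^K\sum_{a\in C}|X_{a+h_r}|^2\le\frac{1+2\epsilon}{q}\,\|u\|^2\|v\|^2. \tag{7}
$$

We call a Pauli sampler a *cone sampler* if all its labels lie in $\bigcup_r(C+h_r)$ for such a list. By (7), a cone sampler with $D'$ rows is a $(\kappa,\eta)$-compression, where

$$
\kappa=(1+2\epsilon)\frac{Kq^3}{D'},\qquad \eta=\text{the fraction of its rows that are zero}. \tag{8}
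$$

## 3. Bounds for General Trees

We now place cone samplers at the nodes of a binary tree with $t=2^L$ leaves, where $L\ge1$. The data are as follows.

**(A1)** The integers $D_0,\ldots,D_{L-1}\ge4$ are powers of four, and $D_0\le n$.

**(A2)** For $1\le j\le L-1$, the map $M_j:\mathbb C^{D_{j-1}}\otimes\mathbb C^{D_{j-1}}\to\mathbb C^{D_j}$ is a cone sampler, with parameters $(\kappa_j,\eta_j)$ given by (8).

Let $\Phi_0$ keep the first $D_0$ coordinates of $\mathbb C^n$, and define

$$
\Phi_j:=M_j(\Phi_{j-1}\otimes\Phi_{j-1}),\qquad
T:=\frac1{\sqrt{D_{L-1}}}\sum_{i=1}^{D_{L-1}}\Phi_{L-1}^{\mathsf T}e_i\otimes\Phi_{L-1}^{\mathsf T}e_i . \tag{9}
$$

**Theorem 1** (Bounds for general trees). *Assume (A1) and (A2), and suppose that $\eta:=\sum_{j=1}^{L-1}2^{L-j}\eta_j<1$. Then the real tensor $T\in(\mathbb C^n)^{\otimes t}$ in (9) satisfies $\|T\|^2\ge1-\eta$ and*

$$
\mathcal E(T)\le\frac{D_{L-1}}{1-\eta}\Big(\frac n{D_0}\Big)^{t}\,\prod_{j=1}^{L-1}\kappa_j^{\,2^{L-j}}. \tag{10}
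$$

**Remarks.**

(a) The main factor in (10) is $D_{L-1}$. Each level doubles the number of tensor factors, while a cone sampler only raises the dimension from $D$ to about $D^{3/2}$. This comparison produces the exponent $\beta$.

(b) The other factors collect the losses at individual nodes. When $t$ is fixed, a constant loss per node is harmless and no shifts are needed. When $n$ is fixed, the loss per node must be close to one, and we use a list of small bias.

## 4. Rates for Tensors of Fixed Order

### 4.1 General Order

Put $e(t):=(3/2)^{\lceil\log_2t\rceil-1}$, so that $e(t)<t^\beta$.

**Corollary 1.** *For all $n\ge2$ and $t\ge2$, a deterministic algorithm running in time $n^{O(t)}$ outputs a nonzero tensor $T\in(\mathbb C^n)^{\otimes t}$ with integer entries such that*

$$
\|T\|_{\rm inj}\le48^t\,n^{-(t-e(t))/2}\,\|T\|. \tag{11}
$$

**Remarks.**

(a) The running time is polynomial in the number of entries. We have $e(t)<t/2$ for every $t\ge4$, and $e(t)/t\to0$. No tensor has injective norm below $n^{-(t-1)/2}\|T\|$.

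(b) Normalize $T$ to have norm one. By duality, its nuclear norm is at least $48^{-t}n^{(t-e(t))/2}$. The bound is robust. If product tensors $w_1,\ldots,w_R$ satisfy $\|T-\sum_iw_i\|\le1/2$ and $\sum_i\|w_i\|^2\le\Lambda$, then $1/2\le\|T\|_{\rm inj}\sqrt{R\Lambda}$, and hence

$$R\ge \frac{n^{t-e(t)}}{4\cdot48^{2t}\Lambda}.$$

**Proof of Corollary 1.** We must show that $\mathcal E(T)\le48^{2t}n^{e(t)}$. For $n\le3$ every nonzero tensor satisfies this bound, so assume $n\ge4$.

First let $t=2^L$. Take $D_0$ to be the largest power of four not exceeding $n$, so that $n/D_0<4$. Given $D_{j-1}=q^2$, let $D_j$ be whichever of $q^3/2$ and $q^3/4$ is a power of four. Then $4\le D_j\le D_{j-1}^{3/2}$. Since $|C|>q^3/2$, we may take the first $D_j$ points of $C$, in lexicographic order, as the labels of $M_j$.

Equation (8) with $K=\epsilon=1$ gives $\kappa_j\le12$ and $\eta_j=0$. Also $D_{L-1}\le n^{(3/2)^{L-1}}$ and $\sum_{j=1}^{L-1}2^{L-j}=t-2$. Theorem 1 therefore yields

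$$\mathcal E(T)\le4^t\,12^{t-2}\,n^{e(t)}\le48^tn^{e(t)}.$$

For general $t$, carry out this construction at order $t'=2^{\lceil\log_2t\rceil}<2t$. Then fix the last $t'-t$ indices so as to maximize the Euclidean norm of the remaining slice. The injective norm does not increase, and the squared Euclidean norm decreases by a factor of at most $n^{t'-t}$. The excess thus does not increase, and $e(t')=e(t)$.

All matrices involved have $n^{O(t)}$ entries. These entries are dyadic rationals with bit length polynomial in $t\log n$. Clearing denominators finishes the proof. ∎

### 4.2 Sign Tensors of Order Three

At order three, Corollary 1 only matches Example 1. We do better by using the label $a\in C$ as one of the three indices.

**Corollary 2.** *For every $n$, one can construct in deterministic polynomial time a tensor $S\in\{-1,1\}^{n\times n\times n}$ with*

$$\|S\|_{\rm inj}\le11\,n^{2/3}=11\,n^{-5/6}\|S\|.$$

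**Remarks.** The positive entries of $S$ form a tripartite hypergraph. Its adjacency tensor differs from the constant tensor $1/2$ by at most $\tfrac{11}2n^{2/3}$ in injective norm. In particular, for vertex sets $V_1,V_2,V_3$ in the three parts, the number of edges between them satisfies

$$
\Big|\,\mathrm{edges}(V_1,V_2,V_3)-\tfrac12|V_1||V_2||V_3|\,\Big|\le\tfrac{11}2\,n^{2/3}\sqrt{|V_1||V_2||V_3|}.
$$

**Proof of Corollary 2.** Let $q\ge2$ be the smallest power of two with $q^3\ge2n$. Then $q^3<16n$ and $|C|\ge n$. For $y,y'\in\mathbb F_q^2$, $i,j\in\mathbb F_q$ and $a=(x,z)\in C$, set

$$
S\big((y,i),(y',j),a\big):=\chi\big(y\cdot y'+x\cdot y'+z\cdot y+ij\big). \tag{12}
$$

Each index takes at least $n$ values. Passing to an $n\times n\times n$ subarray cannot increase the injective norm, so it suffices to bound the norm of (12).

Let $F(y,y')=\chi(y\cdot y')/q$ and $H(i,j)=\chi(ij)/\sqrt q$. Both matrices are orthogonal. The slice of $S$ at $a$ equals $q^{3/2}(W_a^{\mathsf T}F)\otimes H$.

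Take unit vectors $u=\sum_iu_i\otimes e_i$ and $v$, and write $(F\otimes H)v=\sum_iv_i\otimes e_i$. Contracting the first two indices of $S$ with $u$ and $v$ gives the vector

$$
\Big(q^{3/2}\sum_iu_i^{\mathsf T}W_a^{\mathsf T}v_i\Big)_{a\in C}
=q^{5/2}\sum_i\big((v_iu_i^{\mathsf T})_a\big)_{a\in C}.
$$

By Proposition 1 with $K=\epsilon=1$, followed by the Cauchy–Schwarz inequality, its norm is at most

$$
q^{5/2}\sqrt{3/q}\,\sum_i\|u_i\|\|v_i\|\le\sqrt3\,q^2\le\sqrt3\,(16n)^{2/3}\le11n^{2/3}.\qquad∎
$$

## 5. Rates for Many Qubits

The geometric entanglement of a unit vector $\psi\in(\mathbb C^2)^{\otimes t}$ is

$$E_g(\psi):=-\log_2\|\psi\|_{\rm inj}^2=t-\log_2\mathcal E(\psi).$$

In this regime we ask for a description of size polynomial in $t$. One can search for good states on blocks of $O(\log t)$ qubits and take their product, but this loses at least one bit per block, and hence $\Omega(t/\log t)$ bits in all. Theorem 1 gives a power saving.

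### 5.1 Samplers with Small Loss

Let $q=4^k$ and $p=2^\ell$, where $q\ge p^4$. Identify $G$ with $\mathbb F_2^{8k}$. We use the powering construction of Alon, Goldreich, Håstad and Peralta [2]: for $\xi,\zeta\in\mathbb F_p$, let $h(\xi,\zeta)\in G$ consist of the first $8k$ bits of $(\zeta,\zeta\xi,\zeta\xi^2,\ldots)$.

For $c=(x_1,x_2,z_2)\in\mathbb F_q^3$ with $x_1\ne0$, let $\gamma(c)$ be the unique point of $C$ with these three coordinates. Give the index $(c,\xi,\zeta)$ the label $a=\gamma(c)+h(\xi,\zeta)$. Call an index in $\mathbb F_q^3\times\mathbb F_p^2$ *valid* if $x_1\ne0$ and no other pair $(\xi',\zeta')$ satisfies $a+h(\xi',\zeta')\in C$. Let $M_{q,p}$ have the row $X\mapsto X_a$ at each valid index, and a zero row at every other index.

**Lemma 3.** *The map $M_{q,p}$ is a cone sampler with $q^3p^2$ rows and parameters $\kappa\le1+16k/p$ and $\eta\le4/p$. Moreover, there is a quantum circuit with a success flag that, on success, applies $M_{q,p}^{\mathsf T}$ exactly. The circuit can be constructed in deterministic time polynomial in $k$ and $p$.*

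**Proof.** The label of a valid index determines $(\xi,\zeta)$, and then $c$. The labels of the nonzero rows are therefore distinct.

For $b\ne0$, the map $a\mapsto\operatorname{Tr}B(a,b)$ is a nonzero $\mathbb F_2$-linear form. Hence $\operatorname{Tr}B(h(\xi,\zeta),b)=\operatorname{Tr}_{\mathbb F_p/\mathbb F_2}(\zeta P(\xi))$ for a nonzero polynomial $P$ of degree less than $8k$. Averaging over $\zeta$ shows that the bias is the fraction of $\xi$ with $P(\xi)=0$, which is at most $8k/p$. Equation (8) with $K=p^2$ gives the bound on $\kappa$.

To bound $\eta$, fix $g\ne0$. If $Q(a)=Q(a+g)=0$, then $a$ lies in the affine hyperplane $B(a,g)=Q(g)$. The direction space of this hyperplane has dimension three, so it contains a nonzero vector with $x_1=z_1=0$. The form $Q$ is nonzero at that vector. Thus $Q$ restricts to a polynomial of degree exactly two on the hyperplane, and it has at most $2q^2$ zeros there by the Schwartz–Zippel lemma.

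If $\zeta\ne0$, the first $2\ell$ bits of $h(\xi,\zeta)$ distinguish it from $h(\xi',\zeta')$ for every other pair. Each other pair therefore invalidates at most $2q^2$ values of $c$. Counting also the indices with $x_1=0$ or $\zeta=0$, we obtain

$$\eta\le\frac1q+\frac1p+\frac{2p^2}q\le\frac4p.$$

For the circuit, first test validity by running through the $p^2$ shifts, and measure only the result of this test. On valid indices, both the label and its inverse are computable in time polynomial in $k$ and $p$. Reversible computation [5] can thus replace the index by its label $(x,z)$ and return all work qubits to zero. Finally, apply the matrix $F$ of Section 4.2 to the register $z$, and add that register to the first one. This produces

$$q^{-1}\sum_y\chi(z\cdot y)\,e_{y+x}\otimes e_y=W_{(x,z)}/q,$$

as required. The matrix $F$ is an invertible $\mathbb F_2$-linear map followed by Hadamard gates. Each field $\mathbb F_{2^m}$ that we need can be constructed in deterministic time polynomial in $m$ [19]. ∎

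### 5.2 Entanglement Bounds

**Corollary 3.** *A deterministic algorithm, given $t\ge2$, outputs in time polynomial in $t$ a quantum circuit with the following property. The circuit reports success with probability at least $3/4$, and it then holds exactly a fixed $t$-qubit state $\psi$ with*

$$
E_g(\psi)\ge t-O\big(t^\beta(\log t)^{1-\beta}\big). \tag{13}
$$

**Proof.** Let $l=\lceil\log_2(16t^2)\rceil$, $k_0=2l+2$ and $w=4k_0$. Given $k_j$, choose $l_j\in\{l,l+1\}$ such that $3k_j+l_j$ is even, and set

$$k_{j+1}=\frac{3k_j+l_j}2,\qquad q_j=4^{k_j},\qquad p_j=2^{l_j},\qquad D_j=q_j^2.$$

Then $q_j\ge p_j^4$ and $D_{j+1}=q_j^3p_j^2$, so we may take $M_{j+1}=M_{q_j,p_j}$. The recursion gives $k_{j+1}\le2k_j$ and $k_{j+1}+l+1\le\frac32(k_j+l+1)$. Consequently,

$$
4k_j\le2^jw\qquad\text{and}\qquad 4k_j\le(3/2)^{j+1}w. \tag{14}
$$

Write $t=t_0+w\sum_{L\in\mathcal L}2^L$, where $0\le t_0<2w$ and $\mathcal L$ is a set of distinct positive integers. For each $L\in\mathcal L$, form the tensor $T_L$ of (9) with $n=D_0=2^w$, viewing each factor as $w$ qubits. Let $\psi$ be the normalized product of these tensors and $t_0$ qubits in a basis state.

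Fewer than $t$ samplers are used in total. By (14), each has $4k_j\le t$, so Lemma 3 gives $\kappa\le1+1/(4t)$ and $\eta\le1/(4t^2)$. The product of all the $\kappa$'s is at most $e^{1/4}$, and the sum of all the $\eta$'s is at most $1/4$.

Splitting a factor into qubits can only decrease the injective norm, and the excess is multiplicative over disjoint sets of qubits. Since $\frac43e^{1/4}<2$, Theorem 1 and (14) give

$$
\log_2\mathcal E(\psi)\le1+2w+\sum_{L\in\mathcal L}(3/2)^Lw\le1+2w+3w\,(t/w)^\beta .
$$

As $w=\Theta(\log t)$, this proves (13).

To prepare $T_L$, start from the maximally entangled vector in $\mathbb C^{D_{L-1}}\otimes\mathbb C^{D_{L-1}}$ and apply the circuits of Lemma 3 from the root down. The probability that all flags report success is $\prod_L\|T_L\|^2$, which is at least $3/4$ by Theorem 1. ∎

## 6. Discussion

We have constructed tensors of order $t$ and excess $n^{o(t)}$, closing the factor-of-two gap between the explicit and random exponents as the order grows. The construction reduces a statement about all product vectors to the bilinear estimate (7), which in turn follows from the sign of one Gauss sum.

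We do not reach the random bound at any fixed order $t\ge3$. Our excess exponent is $4/3$ at order three and at most $t^\beta$ in general, whereas the optimum is $1$. Pauli samplers with bounded $\kappa$ and $D^\alpha$ rows, for some $\alpha<3/2$, would improve $\beta$ to $\log_2\alpha$.

The rank bound in Section 4.1 requires control of the sizes of the summands. It therefore gives no lower bound on unrestricted tensor rank, for which comparable explicit bounds at slowly growing order would imply formula lower bounds [17]. It would also be interesting to obtain sign tensors of every order with excess $n^{o(t)}$. Such tensors would extend Corollary 2 to hypergraphs of higher uniformity, where the injective norm governs quasirandomness [8, 15, 16].

## Appendix: Proofs for Sections 2 and 3

### A.1 Proof of Lemma 1

Let $D=q^2$, let $N_i$ be the dimension of the domain of $\Phi_i$, and put $\Phi=M(\Phi_1\otimes\Phi_2)$. Clearly $\|\Phi\|_{\rm op}\le1$. For unit product vectors $w_1,w_2$,

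$$
\|\Phi(w_1\otimes w_2)\|^2\le\kappa\frac{D'}{D^2}\|\Phi_1w_1\|^2\|\Phi_2w_2\|^2\le\kappa\kappa_1\kappa_2\frac{D'}{N_1N_2}.
$$

For the Frobenius norm, put $R_i=I-\Phi_i\Phi_i^{\mathsf T}$. Then $R_i\succeq0$ and $\operatorname{tr}R_i\le\eta_iD$. Since $R_1\otimes R_2\succeq0$,

$$\Phi_1\Phi_1^{\mathsf T}\otimes\Phi_2\Phi_2^{\mathsf T}\succeq I-R_1\otimes I-I\otimes R_2 .$$

A nonzero row of $M$ is a vector $\omega=W_a/q$. Because $W_a$ is orthogonal, $\langle\omega,(R_1\otimes I)\omega\rangle=\operatorname{tr}(R_1)/D$, and likewise for $R_2$. The corresponding row of $\Phi$ therefore has squared norm at least $1-\eta_1-\eta_2$. There are at least $(1-\eta)D'$ such rows, so $\|\Phi\|^2\ge(1-\eta-\eta_1-\eta_2)D'$. ∎

### A.2 Proof of Lemma 2

By the choice of $\nu$, the form $x_2^2+x_2z_2+\nu z_2^2$ vanishes only at the origin. The equation $Q=0$ thus has $q$ solutions with $x_1=0$ and $(q-1)q^2$ solutions with $x_1\ne0$. The total is $q^3-q^2+q$, and removing the origin gives $|C|$.

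Let $g(s)=\sum_a\chi(sQ(a))$. Every element of $\mathbb F_q$ is a square, so rescaling $a$ shows that $g(s)$ is the same for all $s\ne0$. Character orthogonality gives

$$q^4+(q-1)g(1)=\sum_sg(s)=q\,(q^3-q^2+q),$$

and hence $g(s)=-q^2$ for $s\ne0$.

For $s\ne0$ we also have $sQ(a)+B(a,b)=sQ(a+b/s)+Q(b)/s$. When $b\ne0$, the term $s=0$ in the following sum vanishes, and so

$$
\sum_{a:\,Q(a)=0}\chi(B(a,b))=\frac1q\sum_s\sum_a\chi\big(sQ(a)+B(a,b)\big)
=-q\sum_{s\ne0}\chi(Q(b)/s)=q-q^2\,\mathbf 1_C(b).
$$

Subtracting the term $a=0$ proves (5). ∎

### A.3 Proof of Proposition 1

Assume $\|u\|=\|v\|=1$, and write $\phi_u(b)=\langle u,W_bu\rangle$. For $X=uv^{\mathsf T}$, equation (3) gives

$$
\sum_a\chi(B(a,b))\,|X_a|^2=\langle X,W_bXW_b^{\mathsf T}\rangle=\phi_u(b)\phi_v(b).
$$

By Fourier inversion, every $f:G\to\mathbb R$ satisfies

$$
\sum_af(a)|X_a|^2=q^{-4}\sum_b\widehat f(b)\,\phi_u(b)\phi_v(b). \tag{15}
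$$

Apply this first to the matrix $\bar uu^{\mathsf T}$. Its coefficients are $\phi_u(a)/q$, and $\phi_{\bar u}=\overline{\phi_u}$ because the $W_b$ are real. Parseval's identity and (15) then give

$$
\sum_a|\phi_u(a)|^2=q^2,\qquad q^2\sum_af(a)|\phi_u(a)|^2=\sum_b\widehat f(b)|\phi_u(b)|^2 .
$$

Take $f=\mathbf 1_C$ and put $\sigma=\sum_{a\in C}|\phi_u(a)|^2$. Using $\phi_u(0)=1$ and Lemma 2, we obtain

$$q^2\sigma=(q-1)(q^2+1)+(q-1)(q^2-1)-q^2\sigma .$$

Thus $\sigma=q-1$, which is (6).

The Cauchy–Schwarz inequality now yields

$$\sum_{b\ne0}|\phi_u(b)\phi_v(b)|\le q^2-1,\qquad\sum_{b\in C}|\phi_u(b)\phi_v(b)|\le q-1 .$$

Finally, take $f=K^{-1}\sum_r\mathbf 1_{C+h_r}$. Then $\widehat f(0)=|C|\le q^3$, and $|\widehat f(b)|\le\epsilon\,(q-1+q^2\mathbf 1_C(b))$ for $b\ne0$. By (15), the left side of (7) is at most

$$
q^{-4}\Big(q^3+\epsilon(q-1)(q^2-1)+\epsilon q^2(q-1)\Big)\le\frac{1+2\epsilon}q.\qquad∎
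$$

### A.4 Proof of Theorem 1

Let $D=D_{L-1}$, and let $M_L$ be the Pauli sampler with the single label $0$, so that $M_LX=\operatorname{tr}(X)/\sqrt D$. For unit vectors $u,v$ we have $|M_L(uv^{\mathsf T})|^2\le1/D$. Hence $M_L$ is a $(D,0)$-compression.

The tensor $T$ is the single row of $M_L(\Phi_{L-1}\otimes\Phi_{L-1})$. This map is built from $t$ copies of the $(n/D_0,0)$-compression $\Phi_0$, from $2^{L-j}$ copies of $M_j$ for each $1\le j\le L-1$, and from one copy of $M_L$. Repeated use of Lemma 1 shows that it is a $(\kappa,\eta)$-compression with

$$\kappa=D_{L-1}\Big(\frac n{D_0}\Big)^t\prod_{j=1}^{L-1}\kappa_j^{\,2^{L-j}}.$$

Its output dimension is one, so Definition 1 gives $\|T\|^2\ge1-\eta$ and $\|T\|_{\rm inj}^2\le\kappa n^{-t}$. This proves (10). ∎
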